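\documentclass[twocolumn,amsmath,amssymb,aps,secnumarabic,%
    nofootinbib,groupedaddress]{revtex4}
\usepackage{times,mathptmx,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vp}{\vec{p}}
\newcommand{\vv}{\vec{v}}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Spherical cap discrepancy of hat-box lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Archimedes' area-preserving map carries a lattice on a cylinder to a finite
subset of the sphere. The most familiar example is the spherical Fibonacci
lattice. Aistleitner, Brauchart, and Dick proved that its cap discrepancy is
$O(N^{-1/2})$, and conjectured that it is $N^{-3/4}$ up to a power of $\log N$.
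We show that the exact order is $N^{-5/8}$, so that the conjecture is false. The
exponent comes from the vertices of the Fibonacci spirals, which all lie at high
latitudes. By splicing three Fibonacci lattices with perpendicular axes, we
obtain explicit sets of $N$ points with cap discrepancy $O(N^{-2/3})$. The best
previous order for an explicit set was $N^{-1/2}$, the same as for random
points.

We also show that the conjectured exponent is correct on average: the
mean-square cap discrepancy of the Fibonacci lattice has the optimal order
$N^{-3/4}$.
\end{abstract}
\maketitle

\section{Introduction}

Let $\sigma$ be area measure on the unit sphere $S^2$, scaled to have mass 1. A
\emph{cap} is a set $C = \{\vp \in S^2 : \vp\cdot\vv \ge t\}$, where $\vv$ is a
unit vector. If $F \subset S^2$ has $N$ points, then its \emph{cap discrepancy}
is
$$D(F) = \sup_C \left| \frac{|F \cap C|}{N} - \sigma(C) \right|.$$
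If we replace the supremum by the root mean square over $\vv \in S^2$ and $t \in
[-1,1]$, we get the \emph{mean-square discrepancy} $D_2(F) \le D(F)$. Beck
\cite{Beck:sums,Beck:upper} proved that $D_2(F) = \Omega(N^{-3/4})$ for every
$F$, and that a suitable random construction achieves $D(F) =
O(N^{-3/4}\sqrt{\log N})$. We call a family of sets \emph{explicit} if its
points are given by a formula, rather than by a random choice or a search. It is
an old question how close an explicit family can come to Beck's bounds.

Lubotzky, Phillips, and Sarnak \cite{LPS} used Hecke operators to reach
$O(N^{-1/3}\log^{2/3}N)$. Aistleitner, Brauchart, and Dick \cite{ABD} reached
$O(N^{-1/2})$, which is also the order for independent random points. The same
order has since been established for the Diamond ensemble \cite{Etayo}, for
HEALPix points \cite{FHM}, and for perturbed lattices \cite{Ferizovic}. To our
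knowledge, no explicit family has been shown to achieve $o(N^{-1/2})$.

The sets of Aistleitner, Brauchart, and Dick come from Archimedes' hat-box
theorem. Put $z = 1-2y$ and $r = \sqrt{1-z^2}$. The theorem says that
$$\Phi(x,y) = (r\cos 2\pi x,\ r\sin 2\pi x,\ z)$$
takes Lebesgue measure on the cylinder $\R/\Z \times [0,1]$ to $\sigma$. Given
$N \ge 2$, a real number $\alpha$, and $0 \le \beta < 1$, we define the
\emph{hat-box lattice}
$$F = \{\Phi(i\alpha,y_i) : 0 \le i < N\}, \qquad y_i = \frac{i+\beta}{N}.$$
Write $\|v\|$ for the distance from $v$ to $\Z$. We say that $F$ is
\emph{$\kappa$-good} if
\begin{equation}\label{e:good}
h\|h\alpha\| \ge \kappa > 0 \quad\text{for all integers } 0 < h < N.
\end{equation}
Both standard versions of the \emph{spherical Fibonacci lattice} are
$\frac14$-good. In one version \cite{SP}, $N$ is arbitrary, $\alpha =
(\sqrt5-1)/2$, and $\beta = \frac12$. In the other \cite{ABD}, $N = f_m$ is a
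Fibonacci number, $\alpha = \pm f_{m-1}/f_m$, and $\beta = 0$. On the strength
of their computations, Aistleitner, Brauchart, and Dick conjectured that the
Fibonacci lattice has discrepancy $O(N^{-3/4}\log^c N)$ for some $c$.

We take our point of view from Kuperberg \cite{Kuperberg}, who used the hat-box
map and other moment maps to assemble cubature formulas from a formula on the
base and lattice rules on the torus fibers. That paper concerns exact
integration of polynomials and does not consider discrepancy. A hat-box lattice
is an extreme case of its twisted product. The formula on the base is a
rectangle rule, each circle fiber receives just one point, and all of the
cancellation comes from the twist $\alpha$. The error for a cap likewise splits
into a negligible error on the base and a sum of errors on the fibers. We will
estimate the second part sharply.

Our main result is that every $\kappa$-good hat-box lattice satisfies
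$$D(F) = \Theta(N^{-5/8}).$$
The reason is geometric. The points of $F$ lie on spirals, the images of lattice
lines. Each spiral has a \emph{vertex}, a point where a circle meets it with
multiplicity 4, and the two curves stay together for about $N^{3/8}$ consecutive
points. Section~\ref{s:circles} shows that there is no higher contact, and that
there are no vertices at latitudes below $45^\circ$. Section~\ref{s:sawtooth}
estimates the fiber errors along a curve of finite contact.
Section~\ref{s:upper} deduces the upper bound (Corollary~\ref{c:upper}). It also
removes the vertices by cutting and pasting, which yields explicit sets with
$$D(F) = O(N^{-2/3})$$
for every $N$ (Corollary~\ref{c:three}). Section~\ref{s:lower} proves the lower
bound (Theorem~\ref{th:lower}), and thereby disproves the conjecture. Finally
Section~\ref{s:mean} shows that $D_2(F) = \Theta(N^{-3/4})$
(Theorem~\ref{th:mean}).

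Throughout, $e(v) = e^{2\pi\sqrt{-1}\,v}$. Implied constants may depend on
$\kappa$, but not on $N$, $\alpha$, $\beta$, or the cap.

\section{Circles on the cylinder}
\label{s:circles}

Consider a cap with $|t| < 1$ whose center $\vv$ has longitude $2\pi x_0$ and
height $c$, with $|c| < 1$. At height $z$, it occupies the arc of longitudes
within $\phi(z)$ of $2\pi x_0$, where $0 \le \phi \le \pi$. Let $[z_1,z_2]$ be
the range of heights of its boundary circle. Outside of this range, $\phi$ is
$0$ or $\pi$. Inside,
$$\cos\phi = \frac{t-cz}{r\sqrt{1-c^2}}.$$
Differentiation gives
\begin{equation}\label{e:slope}
\phi' = \frac{M}{r^2\sqrt{r^2-M^2}}, \qquad M(z) = \frac{c-tz}{\sqrt{1-t^2}},
\end{equation}
and $z_1$ and $z_2$ are the roots of the quadratic $r^2-M^2$. Every affine
function $M$ such that $|M| < r$ somewhere comes from a cap. We can also solve
for $M$:
\begin{equation}\label{e:clairaut}
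M = \frac{r^3\phi'}{\sqrt{1+r^4(\phi')^2}}.
\end{equation}
Thus a circle is a curve along which the right side is affine in $z$. (This
extends Clairaut's relation, the case $t=0$.) Since $\phi'$ changes sign at most
once, $\phi$ has total variation at most $2\pi$. Since
$$\phi'' = \frac{M'r^4 + zM(3r^2-2M^2)}{r^4(r^2-M^2)^{3/2}},$$
the function $\phi''$ changes sign at most four times.

A straight line on the cylinder has constant slope $a$ in place of $\phi'$. Its
vertices are therefore the inflection points of
\begin{equation}\label{e:Ma}
M_a(z) = \frac{ar^3}{\sqrt{1+a^2r^4}}.
\end{equation}
We will locate them in a form that survives rescaling near a pole.

\begin{lemma}\label{l:vertex}
Let $\rho$ be a polynomial of degree 1 or 2 with $\rho'' \le 0$, and let $b \ge
0$. On the interval where $\rho > 0$, define
\begin{align*}
G &= \rho^{3/2}(1+b\rho^2)^{-1/2} & w &= b\rho^2 \\
d &= (\rho')^2 - 2\rho\rho'' & Z &= (\rho')^2/d.
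\end{align*}
Then $d$ is a positive constant, and $G''$ is a negative function times
$$T = w^2 + (4+6Z)w + 3 - 6Z.$$
At each zero of $T$, we have $Z \ge \frac12$ and $dT/d\rho > 0$, and the zero is
simple.
\end{lemma}

If $\rho = r^2$, then $Z = z^2$. So the vertices of a spiral have latitude at
least $45^\circ$.

\begin{proof}
The constant $d$ is the discriminant of $\rho$. Note that $1-Z =
-2\rho\rho''/d$ is a non-negative constant times $\rho$, so that $0 \le Z \le 1$
and $T$ is a function of $\rho$. We compute
\begin{align*}
\frac{dG}{d\rho} &= \frac{\rho^{1/2}(3+w)}{2(1+w)^{3/2}} &
\frac{d^2G}{d\rho^2} &= \frac{3-10w-w^2}{4\rho^{1/2}(1+w)^{5/2}}.
\end{align*}
The chain rule then gives
$$G'' = -\frac{d}{4}\cdot\frac{T}{\rho^{1/2}(1+w)^{5/2}}.$$
Suppose that $T = 0$. Then $Z \ge \frac12$ because $w \ge 0$, and $w < 1$
because $T \ge 8$ when $w \ge 1$. Hence both terms in
$$\rho\,\frac{dT}{d\rho} = 2w(2w+4+6Z) + 6(1-w)(1-Z)$$
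are non-negative. They both vanish only if $w=0$ and $Z=1$, but then $T=-3$.
Finally $\rho' \ne 0$ because $Z > 0$, so the zero is simple.
\end{proof}

We need a version of this lemma that is uniform over all circles. They include
tiny circles, circles that graze a pole, and circles close to a parallel or a
meridian. We can treat all of these at once by stretching the two axes of the
cylinder independently.

\begin{proposition}\label{p:contact}
There is an absolute constant $K$ with the following property. Suppose that $M$
is not identically zero, that $z_1 < z_0 < z_2$, and that $\lambda =
\min(z_0-z_1,z_2-z_0)$. Then for $|u| \le \frac12$ we can write
$$\phi(z_0+\lambda u) = \phi(z_0) + 2\pi Bf(u),$$
where $0 < B \le K$, and $|f^{(j)}| \le K$ for $1 \le j \le 5$, and
$$|f''| + |f'''| + |f''''| \ge 1/K.$$
Moreover $|f''| + |f'''| \ge 1/K$ wherever $(z_0+\lambda u)^2 \le \frac13$.
\end{proposition}

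\begin{proof}
Substitute $z = z_0+\lambda u$ and let $r_0 = r(z_0)$. Define polynomials
$\rho$, $Q$, and $m$ in $u$, and constants $\gamma,\delta > 0$, by
$$\rho = \frac{r^2}{r_0^2}, \qquad \gamma Q = \frac{r^2-M^2}{r_0^2}, \qquad
    \delta m = \frac{M}{r_0},$$
with the normalizations $Q(0) = 1$ and $\max_{|u|\le1}|m| = 1$. Then
\begin{equation}\label{e:rel}
\gamma Q = \rho - \delta^2m^2.
\end{equation}
Each of $\rho$ and $Q$ has the form $(1+k_1u)(1-k_2u)$ with $k_1,k_2 \in [0,1]$,
and for $Q$ one of the two coefficients equals 1. Also $\gamma \le 1$, and
$\delta \le 2$ because $\delta^2m^2 \le \rho \le 4$ on $[-1,1]$. Thus the tuples
$(\rho,Q,m,\gamma,\delta)$ have a compact closure $\mathcal{K}$, on which these
properties persist, except that $\gamma$ and $\delta$ may vanish. For any tuple
in $\mathcal{K}$, let
$$q = \frac{m}{\rho\sqrt{Q}}.$$
This function is analytic on $(-1,1)$, is not identically zero, and depends
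continuously on the tuple.

By \eqref{e:slope}, $\phi'(z_0+\lambda u)$ is a positive multiple of $q(u)$. We
define $f$ by $f(0) = 0$ and $f' = q$, and this determines $B$. The derivatives
of $f$ are bounded by compactness. So is $B$, because $\int_{-1/2}^{1/2}|q|$ is
bounded below and $\phi$ has bounded variation.

For the lower bounds, it suffices by compactness to fix a tuple in $\mathcal{K}$
and a point $|u_0| \le \frac12$ where $q' = q'' = 0$, and to show three things.
First, $\rho$ is not constant. Second, $q'''(u_0) \ne 0$. Third, the quantity
$Z$ of Lemma~\ref{l:vertex} is at least $\frac12$ at $u_0$. (For an actual
circle $Z = z^2$, and $Z$ is continuous wherever $\rho$ is not constant.)

If $\rho = 1$, then the numerator of $q'$ is $2m'Q - mQ'$, which has degree at
most 1. It is not identically zero, because $Q$ has a simple root and so is not
a multiple of $m^2$. Hence $q'$ has no double zero.

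Thus $\rho$ is not constant. It then has a simple root, so $\gamma > 0$ by
\eqref{e:rel}. With $\tilde q = q/\sqrt\gamma$, equation \eqref{e:rel} yields
$$m = \frac{\tilde q\rho^{3/2}}{\sqrt{1+\delta^2\tilde q^2\rho^2}}.$$
Let $a = \tilde q(u_0)$. We have $a \ne 0$, since otherwise the affine function
$m$ would have a double zero. Take $b = \delta^2a^2$ in Lemma~\ref{l:vertex}.
Then $m - aG$ vanishes at $u_0$ to at least the same order as $\tilde q - a$.
Since $m'' = 0$, it follows that $G''(u_0) = 0$, and therefore $Z \ge \frac12$.
If $q'''(u_0)$ were also zero, then $G'''(u_0)$ would be zero, contrary to the
lemma.
\end{proof}

\section{Sawtooth sums}
\label{s:sawtooth}

Let $\psi(v) = v - \lfloor v\rfloor - \frac12$ for $v \notin \Z$. At integers we
allow $\psi$ to take any value in $[-\frac12,\frac12]$. The error on a single
fiber is a combination of values of $\psi$. We will sum these errors with four
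classical estimates.

\begin{description}
\item[1.] By the Erd\H{o}s--Tur\'an and Koksma inequalities \cite[Ch.~2]{KN},
for any real $v_1,\ldots,v_m$ and any integer $H \ge 0$,
$$\sum_i \psi(v_i) = O\Bigl(\frac{m}{H+1} + \sum_{h=1}^H \frac1h
    \Bigl|\sum_i e(hv_i)\Bigr|\Bigr).$$

\item[2.] By the Kusmin--Landau inequality \cite[Thm.~2.1]{GK}, if $\Psi'$ is
monotone and $\|\Psi'\| \ge \Lambda > 0$ on an interval, then the sum of
$e(\Psi(i))$ over the integers in that interval is $O(1/\Lambda)$.

\item[3.] By van der Corput's lemma \cite[\S VIII.1.2]{Stein}, if $|\Psi^{(j)}|
\ge \Lambda > 0$ on an interval, then the integral of $e(\Psi)$ over it is
$O(\Lambda^{-1/j})$. When $j=1$, we require $\Psi'$ to be monotone.

\item[4.] If $|g| \le 1$ and $g$ has total variation $V$ on an interval, then
its sum over a grid of spacing $1/L$ in that interval is $L\int g + O(1+V)$.
\end{description}

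\begin{proposition}\label{p:saw}
Let $k$ be 3 or 4, and let $K \ge 1$. Suppose that $\alpha$ satisfies
\eqref{e:good}, that $1 \le L \le N$, and that $0 \le B \le K$. Let $f$ be a
smooth function on an interval $J$ of length at most 1, with $|f^{(j)}| \le K$
for $1 \le j \le 5$ and
$$|f''| + \cdots + |f^{(k)}| \ge 1/K.$$
Let $x_0$ and $i_0$ be real, let $u_i = (i-i_0)/L$, and let $n = LB$. Then
$$\sum_{u_i \in J} \psi\bigl(i\alpha + x_0 + Bf(u_i)\bigr)
    = O\bigl(n^{\frac12-\frac1{2k}} + \log^2 N\bigr),$$
where the constant depends only on $\kappa$ and $K$.
\end{proposition}

\begin{remark}
Up to a constant factor, $n$ is the number of lattice points in a box that
encloses the curve. For a fixed planar domain, the corresponding exponents go
back to van der Corput when the curvature does not vanish, and to Randol
\cite{Randol} and Colin de Verdi\`ere \cite{CdV} when there are flat points. We
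follow their method. What we need in addition is that the shape of the box does
not matter. This reflects the fact that \eqref{e:good} is unaffected by
stretching the axes, a principle that is basic to the theory of admissible
lattices \cite{Skriganov}.
\end{remark}

\begin{proof}
After cutting $J$ into $O(1)$ pieces, we can assume that a single derivative
$f^{(j)}$ with $2 \le j \le k$ is bounded away from zero. After cutting again,
we can assume that $f'$ is monotone. For $0 < \eps \le 1$, there is then a union
$U_\eps$ of $O(1)$ intervals, of total length $O(\eps^{1/(k-2)})$, such that
$f'' = O(\eps)$ on $U_\eps$ and $|f''| > \eps$ elsewhere. If $j \ge 3$, it is
the set where $|f''| \le \eps$. If $j = 2$, it is either empty or all of $J$.

Apply the first estimate above with $H = \lfloor L/(2+n)^{1/3}\rfloor < N$. Our
sum is then $O(1+n^{1/3} + \sum_{h\le H}|S_h|/h)$, where
$$S_h = \sum_{u_i \in J} e\bigl(hi\alpha + hBf(u_i)\bigr).$$
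Call $h$ \emph{resonant} if $\|h\alpha\| < 2KhB/L$.

If $h$ is not resonant, then $S_h = O(1/\|h\alpha\|)$ by the Kusmin--Landau
inequality. For $Y \le h < \min(2Y,N)$, condition \eqref{e:good} says that the
points $h\alpha \in \R/\Z$ are at distance $\Omega(1/Y)$ from each other and
from 0. So their contribution to $\sum 1/(h\|h\alpha\|)$ is $O(\log 2Y)$. The
non-resonant terms thus total $O(\log^2N)$.

If $h$ is resonant, let $p$ be the integer nearest to $h\alpha$, and put
$$\xi = hB, \qquad \eta = L(h\alpha-p), \qquad \tau = \eta/\xi.$$
Then $|\tau| < 2K$, and $\xi|\eta| \ge \kappa n$ by \eqref{e:good}. Therefore
$$\xi = \Omega(\sqrt n), \qquad \xi \le HB \le n^{2/3}.$$
If we apply \eqref{e:good} to the difference of two values of $h$, we see that
the points $(\xi,\eta)$ are also at distance $\Omega(\sqrt n)$ from each other.
Hence for $X = \Omega(\sqrt n)$, the number of them with $X \le \xi < 2X$ and
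with $\tau$ in a given interval of length $\delta$ is
\begin{equation}\label{e:count}
O\Bigl(\frac{X}{\sqrt n} + \frac{X^2\delta}{n}\Bigr).
\end{equation}
In particular there are $O(n^{1/3})$ resonant values of $h$. Up to a constant
phase, $S_h$ is the sum of $e(\xi(f(u_i)+\tau u_i))$, and this function of $u_i$
has variation $O(\xi)$. So by the fourth estimate,
$$\frac{|S_h|}{h} = \frac{n}{\xi}|I_h| + O(1), \qquad
    I_h = \int_J e\bigl(\xi(f(u)+\tau u)\bigr)\,du.$$
The terms $O(1)$ total $O(n^{1/3})$. If $n$ is bounded, we are done. So we
assume that $n$ is large, and consider one dyadic range $X \le \xi < 2X$ with
$X \ge 1$.

Let $\theta = (k-1)/(k-2)$ and $\eps_0 = X^{-(k-2)/k}$. For $\eps_0 \le \eps \le
1$, call $\tau$ \emph{$\eps$-critical} if $|f'+\tau| \le \eps^\theta$ somewhere
on $U_\eps$. The $\eps$-critical values lie in $O(1)$ intervals of length
$O(\eps^\theta)$. If $\tau$ is not $\eps$-critical, we apply van der Corput's
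lemma with the first derivative on $U_\eps$ and with the second derivative
elsewhere. This gives
$$I_h = O\bigl((X\eps^\theta)^{-1} + (X\eps)^{-1/2}\bigr)
    = O\bigl((X\eps)^{-1/2}\bigr),$$
using $\eps \ge \eps_0$. For every $\tau$, the same lemma with the $j$th
derivative gives
$$I_h = O(X^{-1/k}) = O\bigl((X\eps_0)^{-1/2}\bigr).$$
Now sort the values of $h$ by the least $\eps \in [\eps_0,1]$, among powers of
2, for which $\tau$ is $\eps$-critical. If there is none, take $\eps = 1$. By
\eqref{e:count},
\begin{align*}
\sum_{X\le\xi<2X}|I_h|
    &= O\Bigl(\sum_\eps \Bigl(\frac{X}{\sqrt n} + \frac{X^2\eps^\theta}{n}\Bigr)
    (X\eps)^{-1/2}\Bigr) \\
    &= O\Bigl(\frac{X^{1-1/k}}{\sqrt n} + \frac{X^{3/2}}{n}\Bigr).
\end{align*}
After we multiply by $n/X$, the contribution of this range is
$O(\sqrt n\,X^{-1/k} + X^{1/2})$. The sum over dyadic $X$ from $\Omega(\sqrt n)$
to $n^{2/3}$ is $O(n^{1/2-1/(2k)} + n^{1/3})$, and the first term dominates.
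\end{proof}

\section{Upper bounds and a construction}
\label{s:upper}

We now add up the errors on the base and on the fibers. We allow regions bounded
by several circles so that we can cut and paste afterwards.

\begin{theorem}\label{th:upper}
Let $F$ be a $\kappa$-good hat-box lattice with $N$ points, and let $W$ be a
Boolean combination of $\nu$ caps. Then
$$|F \cap W| = N\sigma(W) + O(N^{3/8}).$$
If $W$ lies in the band $z^2 \le \frac13$, then the error is $O(N^{1/3})$. The
constants depend only on $\kappa$ and $\nu$.
\end{theorem}

\begin{proof}
Cut the range of heights at $\pm1/\sqrt3$, at the top and bottom of each
boundary circle, and wherever two distinct boundary circles meet. There are
$O(1)$ cuts, and at most one point of $F$ lies at the height of each cut.
Between consecutive cuts, the horizontal section of $W$ is empty, or a full
circle, or a fixed pattern of $O(1)$ arcs. The endpoints of the arcs have the
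form $x = x_0 \pm \phi(z)/2\pi$.

The number of points of $i\alpha+\Z$ in an interval with endpoints $x^- \le x^+$
is
$$x^+ - x^- + \psi(i\alpha-x^+) - \psi(i\alpha-x^-),$$
where the values of $\psi$ at integers depend on which endpoints are included.
Let $\ell(y)$ be the length of the section of $W$ at $y$. It follows that
$|F \cap W|$ is $\sum_i\ell(y_i) + O(1)$, plus $O(1)$ sums of the form
\begin{equation}\label{e:fiber}
\pm\sum_i \psi\Bigl(i\alpha - x_0 \mp \frac{\phi(1-2y_i)}{2\pi}\Bigr),
\end{equation}
each taken over an interval of heights within the range $(z_1,z_2)$ of one
circle.

The function $\ell$ has bounded variation, and $\int_0^1\ell\,dy = \sigma(W)$ by
Archimedes' theorem. So the sum on the base is
$$\sum_i \ell(y_i) = N\sigma(W) + O(1).$$

It remains to bound \eqref{e:fiber}. If $M = 0$, then $\phi$ is constant, and
Proposition~\ref{p:saw} with $B = 0$ and $L = N$ gives $O(\log^2N)$. Otherwise
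let $\lambda$ run over the numbers $2^{-j}(z_2-z_1)$ with $j \ge 1$ and $\lambda
\ge 2/N$. For each $\lambda$, take the two intervals of length $\lambda$ centered
at $z_0 = z_1+\lambda$ and $z_0 = z_2-\lambda$. These $O(\log N)$ intervals
cover all but $O(1)$ of the heights in \eqref{e:fiber}. Shrink them so that they
are disjoint and lie in the range of summation.

On each interval, Proposition~\ref{p:contact} verifies the hypotheses of
Proposition~\ref{p:saw} with $k=4$ and $L = N\lambda/2$, after we change the
signs of $u$ and $f$ as needed. Here $n = O(N\lambda)$. So \eqref{e:fiber} is
$$O\Bigl(\sum_\lambda\bigl((N\lambda)^{3/8} + \log^2N\bigr)\Bigr) = O(N^{3/8}).$$
If $W$ lies in the band, then only heights with $z^2 \le \frac13$ occur. We can
then take $k=3$, which replaces $\frac38$ by $\frac13$.
\end{proof}

\begin{corollary}\label{c:upper}
Every $\kappa$-good hat-box lattice, and in particular the spherical Fibonacci
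lattice, has $D(F) = O(N^{-5/8})$.
\end{corollary}

The band in Theorem~\ref{th:upper} is just wide enough for three copies of it to
cover the sphere. Let $F_3$ be the Fibonacci lattice
$$F_3 = \Bigl\{\Phi\Bigl(i\,\frac{\sqrt5-1}{2},\frac{2i+1}{2N}\Bigr)
    : 0 \le i < N\Bigr\}.$$
Let $F_1$ and $F_2$ be its images under the cyclic permutations of the
coordinates, numbered so that the polar axis of $F_j$ is the $j$th axis. Let
$W_j \subset S^2$ consist of the points whose $j$th coordinate is the smallest
in absolute value, with ties going to the least index. Define
$$Y_N = (F_1\cap W_1) \cup (F_2\cap W_2) \cup (F_3\cap W_3).$$

\begin{corollary}\label{c:three}
The set $Y_N$ has $N + O(N^{1/3})$ points, and
$$D(Y_N) = O(N^{-2/3}).$$
The same bound holds after adding or removing any $O(N^{1/3})$ points. In
particular it is attained by explicit sets with exactly $N$ points, for every
$N$.
\end{corollary}

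\begin{proof}
The sets $W_j$ partition the sphere. Each one is a Boolean combination of eight
hemispheres, and on $W_j$ the square of the $j$th coordinate is at most
$\frac13$. Given a cap $C$, apply Theorem~\ref{th:upper} to $F_j$ and $C\cap
W_j$, and sum over $j$. The result is
$$|Y_N\cap C| = N\sigma(C) + O(N^{1/3}).$$
The case $C = S^2$ gives the size of $Y_N$, and the other claims follow.
\end{proof}

\begin{remark}
The idea of covering the sphere with low-latitude parts of several coordinate
grids is familiar in geophysics, for instance in the Yin-Yang grid of Kageyama
and Sato \cite{KS}. There the purpose is to avoid the crowding of grid points at
the poles. Fibonacci points do not crowd, and our purpose is instead to avoid
the vertices.
\end{remark}

\section{A lower bound}
\label{s:lower}

\begin{theorem}\label{th:lower}
Every $\kappa$-good hat-box lattice, and in particular the spherical Fibonacci
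lattice, has $D(F) = \Omega(N^{-5/8})$.
\end{theorem}

\begin{remark}
It is not enough to find a circle that follows a spiral for a long way, because
errors along the rest of the circle could cancel the local effect. We isolate
the effect by spinning the cap around the polar axis and taking one Fourier
coefficient of the error. This is an average over the fibers of the hat-box map,
twisted by a character.
\end{remark}

\begin{proof}
Since $D(F) \ge 1/(2N)$ for any $F$, we can assume that $N$ is large. By
Dirichlet's theorem there are integers $h$ and $p$ such that $0 < h \le \sqrt N$
and $\theta = h\alpha-p$ satisfies $|\theta| \le 1/\sqrt N$. By \eqref{e:good},
$h \ge \kappa\sqrt N$ and $|\theta| \ge \kappa/\sqrt N$. Therefore
$$a = \frac{\pi N|\theta|}{h}$$
lies in the compact interval $[\pi\kappa,\pi/\kappa]$. It is the absolute slope
of a family of lattice lines.

We first choose the cap. Apply Lemma~\ref{l:vertex} with $\rho = r^2$ and $b =
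a^2$, so that the function $M_a$ of \eqref{e:Ma} is $aG$. Then $T > 0$ at $z =
0$, and $T = -3$ at $z = \pm1$. Since $T$ increases with $\rho$ at each of its
zeros, it has exactly two zeros $\pm z_a$. They are simple and depend smoothly
on $a$. Thus $M_a$ is strictly concave on $(-z_a,z_a)$ and strictly convex on
the two outer intervals. It is also even, it has negative derivative on $(0,1)$,
and it vanishes at $\pm1$.

Let $M$ be the tangent line to $M_a$ at $z_a$. Since $0 < M(z_a) < r(z_a)$, it
defines a cap, up to the choice of the longitude $x_0$. By \eqref{e:clairaut},
the zeros of $\phi' \mp a$ are the zeros of $M \mp M_a$ in $(z_1,z_2)$, with the
same multiplicities. We claim the following.

\begin{description}
\item[1.] The only zero of $\phi'-a$ is $z_a$, and its multiplicity is exactly
3. The multiplicity comes from Lemma~\ref{l:vertex}. Convexity gives $M < M_a$
on $(z_a,1]$, and concavity gives $M > M_a$ on $[-z_a,z_a)$. On $[-1,-z_a]$, the
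difference $M-M_a$ is decreasing, so it is positive there too.

\item[2.] The function $\phi'+a$ has at most one zero, which is simple. Indeed,
$M+M_a$ is positive on $[-1,z_a]$ and has negative derivative on $(z_a,1)$.

\item[3.] We have $|\phi'| \to \infty$ at $z_1$ and at $z_2$. This follows from
\eqref{e:slope}, because $M(1) < 0 < M(-1)$ implies that $|M| = r \ne 0$ at both
points.
\end{description}

Let $E(x_0) = |F\cap C| - N\sigma(C)$, where $C$ is this cap with longitude
$2\pi x_0$. The $i$th point of $F$ lies in $C$ when $x_0$ is within
$\phi(1-2y_i)/2\pi$ of $i\alpha$. Hence
$$\int_0^1 E(x_0)e(hx_0)\,dx_0
    = \frac1{\pi h}\sum_{i=0}^{N-1} e(i\theta)\sin\bigl(h\phi(1-2y_i)\bigr).$$
Up to a constant phase, $e(i\theta) = e(N\theta y_i)$. As a function of $y_i$,
the summand thus has total variation $O(\sqrt N)$. We can replace the sum by $N$
times an integral, at a total cost of $O(1)$. The sine vanishes outside of
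$(z_1,z_2)$. If we change variables to $z$, and take the complex conjugate if
$\theta < 0$, we obtain
\begin{equation}\label{e:coef}
\sup_{x_0}|E(x_0)| \ge \frac{N}{4\pi h}\,|I_- - \overline{I_+}| - O(1),
\end{equation}
where
$$I_\pm = \int_{z_1}^{z_2} e\Bigl(\frac{h}{2\pi}(\phi(z)\pm az)\Bigr)\,dz.$$

Use smooth cutoffs to isolate the stationary points. Away from them,
$|\phi'\pm a|$ is bounded below by the three claims, and $\phi'$ has at most
five intervals of monotonicity. So that part of each integral is $O(1/h)$ by van
der Corput's lemma and integration by parts. The stationary point of $I_+$, if
there is one, is non-degenerate, so $I_+ = O(h^{-1/2})$. At $z_a$ the phase of
$I_-$ has a critical point of order exactly 4. The method of stationary phase
\cite[\S VIII.1.3]{Stein} gives
$$|I_-| = 2\,\Gamma\Bigl(\frac54\Bigr)
    \Bigl(\frac{24}{h|\phi''''(z_a)|}\Bigr)^{1/4} + O(h^{-1/2}).$$
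These estimates are uniform, because all of the data depend smoothly on $a$ and
$a$ lies in a compact interval. Since $h = \Theta(\sqrt N)$, the right side of
\eqref{e:coef} is $\Omega(Nh^{-5/4}) = \Omega(N^{3/8})$.
\end{proof}

\section{The mean-square discrepancy}
\label{s:mean}

The caps in Section~\ref{s:lower} are exceptional, and they do not affect the
order of the average. To prove this, we use the known fact that $D_2(F)$ is the
worst-case error of the equal-weight cubature formula $F$ on the unit ball of
the Sobolev space $H^{3/2}(S^2)$, for one of the equivalent norms on that space
\cite{BD,BSSW}.

\begin{theorem}\label{th:mean}
Let $F$ be a $\kappa$-good hat-box lattice and let $1 < s < 2$. For every $g \in
H^s(S^2)$,
$$\Bigl|\frac1N\sum_{\vp\in F} g(\vp) - \int g\,d\sigma\Bigr|
    = O\bigl(N^{-s/2}\|g\|_{H^s}\bigr),$$
where the constant depends only on $\kappa$ and $s$. In particular, $D_2(F) =
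\Theta(N^{-3/4})$.
\end{theorem}

\begin{remark}
In the terminology of Brauchart, Saff, Sloan, and Womersley \cite{BSSW}, the
Fibonacci lattices are QMC designs for every $1 < s < 2$. Brauchart and Dick
\cite{BD} conjectured the rate $N^{-3/4}$ for the analogous lifts of digital
nets. By Stolarsky's invariance principle \cite{Stolarsky}, the last claim of
the theorem says that the Euclidean distances between all ordered pairs of
points of $F$ add up to $\frac43N^2 - \Theta(\sqrt N)$.
\end{remark}

\begin{proof}
We can assume that $g$ is smooth and that $\|g\|_{H^s} = 1$. Then $g = O(1)$ by
the Sobolev embedding theorem. Choose a smooth $\omega \ge 0$ supported in
$[\frac12,2]$ with $\sum_{j\in\Z}\omega(2^ju) = 1$ for $u > 0$. Split $g$ using
the cutoffs $\omega(y/\delta)$ and $\omega((1-y)/\delta)$, for $\delta =
\frac14,\frac18,\ldots$, together with one cutoff for the rest. The pieces with
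$\delta < 1/N$, together with the poles, have total area $O(1/N)$ and contain
$O(1)$ points of $F$. They contribute $O(1/N)$ to the error.

Consider a northern piece with $\delta \ge 1/N$, and rescale it to the function
$$G(x,u) = \omega(u)\,g(\Phi(x,\delta u))$$
on $\R/\Z\times\R$. We claim that $\|G\|_{H^s} = O(1)$. Indeed, $\sqrt y\,e(x)$
is a smooth coordinate on the northern hemisphere. In this coordinate, $G$ comes
from $g$ by a dilation by $\sqrt\delta$, followed by a fixed diffeomorphism of
an annulus and a fixed cutoff. The dilation multiplies the Sobolev seminorm of
order $s$ by $\delta^{(s-1)/2} \le 1$, and it does not increase the supremum.
These two quantities control the $H^s$ norm on a fixed disk.

Let $n = N\delta$. By Poisson summation, the error for this piece is at most
$$\delta\sum_{\zeta\ne0}|\widehat G(\zeta)|, \qquad
    \zeta = (h,\,n(p-h\alpha)), \quad (h,p)\in\Z^2.$$
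The lattice of these $\zeta$ has minimum distance $\Omega(\sqrt n)$. This
follows from \eqref{e:good} if $0 < |h| < N$, and from $1 \le n \le N$
otherwise. Hence
$$\sum_{\zeta\ne0}|\zeta|^{-2s} = O(n^{-s}).$$
On the other hand, $|\widehat G(h,\eta)|^2$ is at most a constant times the
integral of $|\widehat G|^2 + |\partial_\eta\widehat G|^2$ over the unit
interval centered at $\eta$. For a fixed $h$ these intervals do not overlap, so
$$\sum_{\zeta}|\zeta|^{2s}|\widehat G(\zeta)|^2
    = O\bigl(\|G\|_{H^s}^2 + \|uG\|_{H^s}^2\bigr) = O(1).$$
By the Cauchy--Schwarz inequality, the error for this piece is
$O(\delta^{1-s/2}N^{-s/2})$. The southern pieces are the same, and so is the
middle piece with $\delta = 1$. The sum over $\delta$ converges because $s < 2$.

The case $s = \frac32$ gives $D_2(F) = O(N^{-3/4})$, and the reverse inequality
is Beck's.
\end{proof}

\section{Other comments}
\label{s:other}

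Theorem~\ref{th:lower} is consistent with the computations that suggested the
conjecture. The conjectured and true orders differ by a factor of $N^{1/8}$,
which is still less than $\log N$ at $N = 10^{10}$. We have not tried to
estimate the constants in our bounds.

We have not solved the larger problem of finding explicit sets with discrepancy
$N^{-3/4+o(1)}$. The exponent $\frac23$ in Corollary~\ref{c:three} corresponds
to the classical error term in the Gauss circle problem, which can be improved
by deeper methods. We do not expect those methods to help for $Y_N$. Every
spiral meets its osculating circles with multiplicity at least 3, and this
should force errors of order $N^{1/3}$ in the count. We conjecture that
$N^{-2/3}$ is a lower bound for any construction that applies a fixed, piecewise
smooth, area-preserving map to a planar lattice. If so, a better explicit set
will need a twist that does not vary smoothly from fiber to fiber.

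Aistleitner, Brauchart, and Dick also studied lifts of digital nets. Our
arguments use the lattice structure throughout, and they say nothing about that
case.

Finally, the hat-box map has a counterpart in higher dimensions, the moment map
from $S^{2n-1}$ to a simplex with $n$-torus fibers \cite{Kuperberg}. It would be
interesting to know the cap discrepancy of admissible lattices in those
coordinates. The answer should again be governed by the worst contact between a
hypersphere and a lattice hyperplane.

\end{document}
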